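# Mixing diffeomorphisms in the closure of the conjugacy class of any Liouville rotation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a nontrivial volume-preserving circle action on a compact connected manifold $M$, and let $\alpha$ be Liouville. Fayad and Saprykina proved that weak mixing is generic in the $C^\infty$ closure $\mathcal A_\alpha(M)$ of the conjugacy class of $S_\alpha$. We prove that, if $\dim M\ge3$, diffeomorphisms that are mixing of all orders are dense in $\mathcal A_\alpha(M)$. This answers two questions of Fayad and Katok. We also prove that every compact connected manifold of dimension at least three, with or without a circle action, carries a smooth volume-preserving mixing flow of zero topological entropy.

## 1. Introduction

Throughout, $M$ is a compact connected smooth manifold of dimension $m$, possibly with boundary, and $\mu$ is a probability measure with smooth positive density. Let $\mathcal D$ be the group of $\mu$-preserving $C^\infty$ diffeomorphisms with the $C^\infty$ topology. It is a completely metrizable topological group. For a smooth $\mu$-preserving action $(S_t)$ of $\mathbb T=\mathbb R/\mathbb Z$, put
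$$\mathcal A_\alpha(M)=\overline{\{hS_\alpha h^{-1}:h\in\mathcal D\}}.$$
Define $\mathcal A^0_\alpha(M)\subset \mathcal A_\alpha(M)$ in the same way, using only conjugacies isotopic to the identity.

### Previous results

Refining the method of Anosov and Katok [AK], Fayad and Saprykina [FS, Theorem 1.1] proved that weak mixing is generic in $\mathcal A_\alpha(M)$ when $m\ge2$, the action is nontrivial and $\alpha$ is Liouville. Under the same hypotheses, $\mathcal A_\alpha(M)$ was later shown to contain:

- nonstandard realizations of the circle rotation by $\alpha$ [FSW];
- a dense set of weakly mixing maps preserving a measurable Riemannian metric [GK];
- maps whose spectral type is disjoint from its convolutions [Ku].

None of these constructions gives mixing.

Fayad constructed mixing reparametrizations of linear flows on $\mathbb T^m$, $m\geq 3$, including examples with singular spectrum [F1, F2]. Fayad and Katok [FK] obtained mixing maps in the closure of the conjugates of elements of a $\mathbb T^3$-action. For circle actions they asked two questions.

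1. Are there a circle action and a number $\alpha$ such that $\mathcal A_\alpha$ contains a mixing transformation? This is Problem 2.2 in the arXiv version of [FK].
2. For a coordinate circle action on $\mathbb T^m$, is some mixing diffeomorphism a limit of conjugates of elements of the action, by volume-preserving conjugacies homotopic to the identity?

On an arbitrary manifold of dimension at least three, Anosov [An] constructed ergodic flows. Hu, Pesin and Talitskaya [HPT] constructed Bernoulli flows, which have positive entropy. As far as I know, all previous smooth volume-preserving mixing systems of zero entropy require a special manifold.

### New results

**Theorem A.** *Let $m\ge3$, let $S$ be any nontrivial smooth $\mu$-preserving circle action on $M$, and let $\alpha$ be any Liouville number. The diffeomorphisms that are mixing of all orders, have purely singular spectrum and have zero topological entropy are dense in $\mathcal A_\alpha(M)$, and also in $\mathcal A^0_\alpha(M)$.*

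*Those approximating $S_\alpha$ itself can be chosen to have the same infinite jet as $S_\alpha$ on $\partial M$ and at all points with nontrivial stabilizer.*

Thus the answer to the first question is yes for every nontrivial action in dimension at least three and every Liouville $\alpha$. The answer to the second is yes for all $m\ge3$. Since weak mixing is a $G_\delta$ property, Theorem A contains the theorem of Fayad and Saprykina for $m\ge3$.

If no rotation number is prescribed, the circle action is unnecessary.

**Theorem B.** *Let $m\ge3$. There are arbitrarily $C^\infty$-small $\mu$-preserving vector fields on $M$, vanishing to infinite order on $\partial M$, whose flows are mixing of all orders, have purely singular spectrum and have zero topological entropy.*

The statements are sharp in two respects.

*"Dense" cannot be replaced by "generic" in Theorem A.* For each $n$, the set of $f$ with $d_{C^0}(f^t,\mathrm{id})<1/n$ for some $t\ge n$ is open and contains every conjugate of $S_\alpha$. So a generic element of $\mathcal A_\alpha(M)$ is rigid, and hence not mixing.

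*Both theorems fail on the two-dimensional disc.* There, a transitive smooth area-preserving diffeomorphism of zero topological entropy is a pseudo-rotation, by a theorem of Franks and Handel. It is rigid if its rotation number is not Brjuno. See [AFLXZ, §2] for both facts. Non-Brjuno numbers are Liouville, so Theorem A fails. Theorem B fails because an area-preserving flow of the disc preserves its Hamiltonian.

### The idea

We approximate by twist maps $(\theta,y)\mapsto(\theta+\omega(y),y)$ rather than by rotations. However weak the twist, such a map mixes along its invariant circles at *all* large times. In dimension at least three, suitable twists can be removed by an arbitrarily small local perturbation (Lemma 6). We can therefore remove the twist in an invariant set of small measure, redistribute the circles there, and twist again. Meanwhile the rest of the manifold keeps mixing, so no rigidity time appears.

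Lemmas 2 and 8 are standard steps from [AK, FS]. Lemma 3 is the phenomenon called Keplerian shear in [T]. The idea of obtaining singular spectrum from almost periodicity on small sets, and then applying Host's theorem, comes from [F2]. The slow transverse drift in Section 5 is in the spirit of [An].

## 2. Preliminaries

From now on $m\ge3$. Lebesgue measure is written $|\cdot|$. For an open set $O$, let $\mathcal G(O)$ be the group of time-one maps of compactly supported volume-preserving isotopies of $O$. Its elements are extended by the identity outside $O$.

We will twice use the following area-preserving diffeomorphism from $(-1,1)^2$ onto the open disc of radius $R=2/\sqrt\pi$:
$$(s,t)\mapsto\Big(\xi(s),\,t\sqrt{R^2-\xi(s)^2}\Big),\qquad\text{where }\int_0^{\xi(s)}\sqrt{R^2-z^2}\,dz=s. \tag{1}$$
It sends the halves $\{\pm s>0\}$ to half-discs.

**Lemma 1 (coordinates).**

(a) *There is a volume-preserving diffeomorphism from $\mathbb T^2\times(0,1)^{m-2}$ onto an open subset of $\operatorname{int}M$ of full measure.*

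(b) *For an effective $\mu$-preserving circle action, there is such a diffeomorphism from $\mathbb T\times(0,1)^{m-1}$, in which $S_t(\theta,y)=(\theta+t,y)$.*

*Proof.* Let $N$ be a connected $k$-manifold without boundary, with a smooth positive probability density. For a complete metric, the complement of the cut locus of a point is open, has full measure, and is diffeomorphic to $\mathbb R^k$. Two volume forms on $\mathbb R^k$ with the same finite total volume are diffeomorphic [GS]. Hence $N$ contains a full-measure open copy of $(0,1)^k$ with Lebesgue measure.

For (a), take $N=\operatorname{int}M$. By (1) and polar coordinates, a punctured square is area-preservingly diffeomorphic to $\mathbb T\times(0,1)$. Apply this twice.

For (b), which is also [FSW, Proposition 1], let $N$ be the space of free interior orbits. By the principal orbit theorem, these orbits form an open set of full measure and $N$ is connected. The principal circle bundle is trivial over the cube, and an invariant density is independent of $\theta$. ∎

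**Lemma 2 (spreading).** *Let $W\subset\mathbb R^k$, $k\ge1$, be an open box, and let $\pi:(0,1)\times W\to W$ be the projection. Given finitely many $\varphi_i\in L^1(W)$ and $\varepsilon>0$, there is $\kappa\in\mathcal G((0,1)\times W)$ such that, for all $i$,*
$$\int_W\Big|\int_0^1\varphi_i(\pi\kappa(s,y))\,ds-\frac1{|W|}\int_W\varphi_i\Big|\,dy<\varepsilon .$$

*Proof.* First, any permutation of the congruent boxes of a grid in $(0,1)\times W$ is realized by an element of $\mathcal G((0,1)\times W)$, up to sets of arbitrarily small measure. It suffices to exchange two boxes with a common face. By (1), their union is identified with the product of a disc and a box $W'$ (a point if $k=1$), the two boxes corresponding to half-discs. Use
$$(z,w)\mapsto\big(e^{i\pi\chi(|z|^2,w)}z,\ w\big),$$
where $\chi(|z|^2,w)$ is compactly supported and equals $1$ outside a set of small measure.

By $L^1$ approximation, we may assume that the $\varphi_i$ are constant on the boxes $W_1,\dots,W_N$ of a grid in $W$. Divide $(0,1)$ into equal intervals $I_1,\dots,I_N$. Take for $\kappa$ a sufficiently accurate realization of the permutation $I_j\times W_l\mapsto I_l\times W_j$. ∎

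For a function $b(\theta,y)$, write $Eb(y)=\int_{\mathbb T}b(\theta,y)\,d\theta$.

**Lemma 3 (shear).** *Let $N$ be an open set of finite volume in $\mathbb R^k$ or $\mathbb T\times\mathbb R^{k-1}$. Let $\omega\in C^\infty(N)$ and $T(\theta,y)=(\theta+\omega(y),y)$. If $b$ is real and measurable with $|b|\le1$, then*
$$\limsup_{t\to\infty}\Big|\int_{\mathbb T\times N}(b\circ T^t)\,b\Big|\le|\{d\omega=0\}|+\|Eb\|_{L^1(N)}.$$

*Proof.* Put $N'=\{d\omega\ne0\}$, and let $b_l(y)$ be the Fourier coefficients of $b$ in $\theta$. The integral over $\mathbb T\times N'$ is
$$\sum_{l\in\mathbb Z}\int_{N'}|b_l(y)|^2e^{2\pi ilt\omega(y)}\,dy .$$
On $N'$ the map $\omega$ is a submersion, so it pushes absolutely continuous measures to absolutely continuous measures. By the Riemann–Lebesgue lemma and dominated convergence in $l$, the sum tends to $\int_{N'}|Eb|^2\le\|Eb\|_1$. The remaining integral is at most $|N\setminus N'|$ in absolute value. ∎

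## 3. A criterion for mixing of a limit

Fix continuous real functions $a_1,a_2,\dots$ on $M$, with $|a_i|\le1$ and $\int a_i\,d\mu=0$, whose scalar multiples are dense among real $L^2$ functions of mean zero. For $F\in\mathcal D$, let $U_Fa=a\circ F$ and
$$c_i(F)=\limsup_{t\to+\infty}|\langle U_F^ta_i,a_i\rangle|.$$

A *marked map* is a pair $(F,A)$, where $F\in\mathcal D$ and $A$ is an $F$-invariant Borel set such that $L^2(A)$ is spanned by eigenfunctions of $U_F$. The set $A$ may be empty.

**Proposition 4.** *To each marked map $(F,A)$ and each $k\ge1$ one can assign a closed neighbourhood $\mathcal N_k(F,A)$ of $F$ in $\mathcal D$ with the following property. Suppose that a sequence of marked maps $(F_k,A_k)$ satisfies:*

- (i) *$F_k$ and $F_{k+1}$ agree on a common invariant set of measure at least $1-\eta_k$, where $\eta_k\to0$;*
- (ii) *$c_i(F_k)\to0$ as $k\to\infty$, for every $i$;*
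- (iii) *there are finite sets $K_n\subset\mathbb N$, with $\min K_n\to\infty$, such that the sets $A_k$, $k\in K_n$, are disjoint and their total measure tends to $1$;*
- (iv) *for infinitely many $k$, $\sup\|DF_k^t\|=O(t)$ as $t\to\infty$.*

*Then every $f\in\bigcap_k\mathcal N_k(F_k,A_k)$ is mixing of all orders, has purely singular spectrum and has zero topological entropy.*

*Proof.* Given $(F,A)$ and $k$, choose $T\ge k$ such that
$$|\langle U_F^ta_i,a_i\rangle|\le c_i(F)+1/k\qquad(t\ge T,\ i\le k).$$
The spectral measures of the functions $a_i1_A$ under $U_F$ are atomic. So there is a continuous function $\chi$ from the unit circle to $[0,1]$, whose support has length less than $2^{-k}$, such that
$$\|(1-\chi(U_F))(a_i1_A)\|_2<2^{-k}\qquad(i\le k).$$

Choose $\mathcal N_k(F,A)$ so small that each $G$ in it satisfies, for all $i\le k$,
$$\|U_G^ta_i-U_F^ta_i\|_2\le1/k\quad(0\le t\le T),\qquad \|(1-\chi(U_G))(a_i1_A)\|_2\le2^{-k}.$$
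This is possible because $G\mapsto U_G^{\pm1}$ is strongly continuous and $\chi$ is a uniform limit of trigonometric polynomials. If $\sup\|DF^t\|=O(t)$, also fix $t_0$ with $\sup\|DF^{t_0}\|<e^{t_0/k}$, and require $\sup\|DG^{t_0}\|\le e^{t_0/k}$.

Let $T_k$ and $\chi_k$ be the choices made for $(F_k,A_k)$ and $k$.

*Mixing.* For large $t$, let $k$ be the least index with $T_k\ge t$. Then $T_{k-1}<t\le T_k$, and $k\to\infty$ as $t\to\infty$. By (i), the correlations of $a_i$ under $F_k$ and $F_{k-1}$ differ by at most $2\eta_{k-1}$ **at every time**. Hence, once $k>i$,
$$|\langle U_f^ta_i,a_i\rangle|\le\frac1k+2\eta_{k-1}+c_i(F_{k-1})+\frac1{k-1}.$$
The right side tends to zero. By density, $\langle U_f^ta,a\rangle\to0$ for all real $a\in L^2$ of mean zero. Testing against the vectors $U_f^sa$ and their orthogonal complement shows that $U_f^ta\to0$ weakly. So $f$ is mixing.

*Spectrum.* Let $P$ be the projection-valued spectral measure of $U_f$, and let $Z_l=\bigcup_{k\ge l}\operatorname{supp}\chi_k$. If $\min K_n\ge\max(i,l)$, then
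$$\|P(Z_l^c)a_i\|_2\le\sum_{k\in K_n}2^{-k}+\Big(1-\sum_{k\in K_n}\mu(A_k)\Big)^{1/2}.$$
Letting $n\to\infty$ gives $P(Z_l^c)a_i=0$. Thus the spectral measures of all the $a_i$ are carried by the null set $\bigcap_lZ_l$, and the spectrum is singular. By Host's theorem [H], a mixing transformation with singular spectrum is mixing of all orders.

*Entropy.* For every $t\ge1$ we have $h_{\rm top}(f)\le\frac mt\log^+\sup\|Df^t\|$. By (iv), $h_{\rm top}(f)\le m/k$ for infinitely many $k$. ∎

In both constructions below, $F_{k+1}$ can be taken arbitrarily close to $F_k$ after all earlier choices have been made. We can therefore keep $F_{k+1}$ in the interior of $\mathcal N_j(F_j,A_j)$ for all $j\le k$, and make the sequence converge as near to its starting point as we wish. The limit lies in every $\mathcal N_k(F_k,A_k)$. So only (i)–(iv) will need checking.

## 4. Proof of Theorem A

We may assume that the action is effective. Indeed, $S_t=S'_{lt}$ for an effective action $S'$ and an integer $l\ge1$, and $l\alpha$ is Liouville.

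Put $d=m-1\ge2$ and $\Omega=(0,1)^d$. By Lemma 1(b), regard $\mathbb T\times\Omega$ as an open subset of $M$ of full measure. For open $U\subset\Omega$, write $\mathcal G_U=\mathcal G(\mathbb T\times U)$. For $\psi\in C_c^\infty(\Omega)$, define elements of $\mathcal D$ by
$$\sigma_\psi(\theta,y)=(\theta+\psi(y),y),\qquad T_\psi=\sigma_\psi S_\alpha .$$

Since $\alpha$ is Liouville, there is a sequence of fractions $p/q$, with $q\to\infty$, such that
$$\beta:=q\alpha-p\ne0,\qquad q^k\beta\to0\quad\text{for every }k. \tag{2}$$
All limits in $q$ are taken along this sequence. The maps in each such limit equal $S_\alpha$ outside a fixed compact subset of $\mathbb T\times\Omega$. Their convergence in $\mathcal D$ can therefore be checked in coordinates.

### 4.1. A loop of diffeomorphisms

**Lemma 5.** *There are open cubes $Q\subset Q^*\subset\mathbb R^d$ and a smooth loop $(B_s)_{s\in\mathbb T}$ in $\mathcal G(Q^*)$, smoothly homotopic in $\mathcal G(Q^*)$ to the constant identity loop, such that*
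$$B_{s+t}(y)=B_s(y+te_1)\qquad\text{whenever } y,\ y+te_1\in Q. \tag{3}$$

*Proof.* We first work in $\mathbb R^2=\mathbb C$. Consider the figure-eight curve
$$\gamma(s)=(\sin2\pi s,\ \sin4\pi s).$$
When the first component of $\gamma'$ vanishes, the second is negative. So $\gamma'$ omits a closed ray, and $\gamma'=e^{a+ib}$ for smooth *periodic* real functions $a$ and $b$.

Put $n=i\gamma'/|\gamma'|^2$. The map $(s,v)\mapsto\gamma(s)+vn(s)$ has Jacobian $1+v\det(n',n)$. Replace $v$, near $0$, by the coordinate $v+\frac12v^2\det(n',n)$. This gives an area-preserving immersion $\iota:\mathbb T\times(-\epsilon,\epsilon)\to\mathbb R^2$.

On a small disc $D$ centred at $0$, all the maps
$$L_s(y_1,y_2)=\iota(s+y_1,y_2)$$
are area-preserving embeddings, and they satisfy (3).

This loop of embeddings is contractible. The formula
$$\lambda L_s(0)+\lambda^{-1}\big(L_s(\lambda y)-L_s(0)\big),\qquad 0\le\lambda\le1,$$
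is smooth at $\lambda=0$ and joins $L_s$ to the linear map
$$DL_s(0)=\operatorname{Rot}(b(s))\operatorname{diag}(e^{a(s)},e^{-a(s)}).$$
Scaling $a$ and $b$ to zero joins this map to the identity. Concatenating, we get area-preserving embeddings $L_{s,\lambda}:D\to\mathbb R^2$, smooth in $(s,\lambda)\in\mathbb T\times[0,1]$, with $L_{s,0}$ the inclusion and $L_{s,1}=L_s$.

The field $(\partial_\lambda L_{s,\lambda})\circ L_{s,\lambda}^{-1}$ is divergence-free on the simply connected set $L_{s,\lambda}(D)$. Let $K_{s,\lambda}$ be its Hamiltonian, normalized to vanish at $L_{s,\lambda}(0)$. Choose $\chi\in C_c^\infty(D\times\mathbb R^{d-2})$ equal to $1$ on an open cube $Q$. Extend the function
$$K_{s,\lambda}(z)\,\chi(L_{s,\lambda}^{-1}z,w),\qquad (z,w)\in\mathbb R^2\times\mathbb R^{d-2},$$
by zero. Take its Hamiltonian field in $z$, with $w$ as a parameter, and integrate from time $0$ to time $\lambda$.

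The resulting diffeomorphisms $B_{s,\lambda}$ preserve volume and depend smoothly on $(s,\lambda)$. They are supported in a fixed compact subset of some cube $Q^*$, and they equal $L_{s,\lambda}\times\mathrm{id}$ on $Q$. Take $B_s=B_{s,1}$. ∎

### 4.2. Removable twists

For open $U\subset\Omega$, let $\mathcal R(U)$ be the set of $\psi\in C_c^\infty(U)$ such that
$$T_{\lambda\psi}\in\overline{\{gS_\alpha g^{-1}:g\in\mathcal G_U\}}\qquad\text{for every }\lambda\in\mathbb R .$$

If $\psi_0\in C_c^\infty(\Omega)$ vanishes on $U$, then $\sigma_{\psi_0}$ commutes with $\mathcal G_U$. Hence
$$\psi\in\mathcal R(U),\ \ \psi_0|_U=0\quad\Longrightarrow\quad T_{\psi_0+\psi}\in\overline{\{gT_{\psi_0}g^{-1}:g\in\mathcal G_U\}}. \tag{4}$$
The closure in the definition of $\mathcal R(U)$ is invariant under conjugation by $\mathcal G_U$. So (4), applied to a smaller set $U'\subset U$, gives
$$\psi_0\in\mathcal R(U),\ \ \psi\in\mathcal R(U'),\ \ \psi_0|_{U'}=0\quad\Longrightarrow\quad\psi_0+\psi\in\mathcal R(U). \tag{5}$$
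In particular, a finite sum of elements of $\mathcal R(U_j)$, for disjoint $U_j\subset U$, belongs to $\mathcal R(U)$.

**Lemma 6 (removing a twist).** *Let $C\subset\Omega$ be an open cube, and let $C'\subset C$ be the image of $Q$ under the dilation and translation taking $Q^*$ to $C$. Then $\partial_1u\in\mathcal R(C)$ for every $u\in C_c^\infty(C')$.*

*Proof.* Transport the loop of Lemma 5 to $C$. If $\ell$ is the ratio of the dilation, then (3) becomes $B_{s+t}(y)=B_s(y+\ell te_1)$ on $C'$.

The map $h_q(\theta,y)=(\theta,B_{q\theta}^{-1}y)$ belongs to $\mathcal G_C$, because the loop is contractible. We have
$$P_q(\theta,y):=h_qS_\alpha h_q^{-1}(\theta,y)=\big(\theta+\alpha,\ B_{q\theta+\beta}^{-1}B_{q\theta}\,y\big).$$
Write $B_{s+t}^{-1}B_sy=y+t\,v(t,s,y)$ with $v$ smooth. Then $\|P_q-S_\alpha\|_{C^k}=O(q^k|\beta|)$, so $P_q\to S_\alpha$ by (2).

Choose open sets with $\operatorname{supp}u\subset V'\Subset V\Subset C'$, and put $\tau=\ell\beta$. For large $q$ and $y\in V$, we have exactly
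$$P_q(\theta,y)=(\theta+\alpha,\ y-\tau e_1).$$
Now put $g_q=\sigma_{-u/\tau}\,h_q\in\mathcal G_C$. For $y\in V$,
$$g_qS_\alpha g_q^{-1}(\theta,y)=\Big(\theta+\alpha+\frac{u(y)-u(y-\tau e_1)}{\tau},\ y-\tau e_1\Big).$$
This converges with all derivatives to $T_{\partial_1u}$.

For $y\notin\overline{V'}$ and large $q$, neither $y$ nor the $\Omega$-component of $P_q(\theta,y)$ lies in $\operatorname{supp}u$. On this region, therefore, $g_qS_\alpha g_q^{-1}=P_q$, which converges to $S_\alpha=T_{\partial_1u}$.

The two regions cover $\mathbb T\times\Omega$, so $g_qS_\alpha g_q^{-1}\to T_{\partial_1u}$. The same argument applies to $\lambda u$. ∎

**Lemma 7.** *For every open $U\subset\Omega$ and every $\varepsilon>0$, there is $\psi\in\mathcal R(U)$ with $|U\cap\{d\psi=0\}|<\varepsilon$.*

*Proof.* Take a closed ball $\{|y-y_0|\le\rho\}\subset Q$, and let it occupy the fraction $2c$ of $Q^*$. Let
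$$u(y)=\exp\big(-1/(\rho^2-|y-y_0|^2)\big)$$
inside the ball, and $u=0$ elsewhere. The function $\partial_1u$ is analytic and nonconstant in the open ball, so its differential is nonzero almost everywhere there. By rescaling and Lemma 6, every cube $C\subset\Omega$ carries some $\psi_C\in\mathcal R(C)$ whose support has measure $2c|C|$, with $d\psi_C\ne0$ almost everywhere on the support.

Suppose that $\psi\in\mathcal R(U)$ and $d\psi\ne0$ almost everywhere on $\operatorname{supp}\psi$. Choose finitely many disjoint open cubes in $U\setminus\operatorname{supp}\psi$ that fill at least half its measure, and add the corresponding functions $\psi_C$ to $\psi$. By (5), the new function has the same two properties. The measure of $U\setminus\operatorname{supp}\psi$ has been multiplied by at most $1-c$. Start from $\psi=0$ and repeat finitely many times. ∎

### 4.3. Averaging in a box

For an open box $W\subset\Omega$, let $\Pi_W$ be the operator on $L^1(\Omega)$ that replaces a function on $W$ by its mean over $W$ and leaves it unchanged elsewhere. It is a contraction.

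**Lemma 8.** *Given finitely many $b_i\in C(M)$ and $\varepsilon>0$, there are $h\in\mathcal G_W$, with $hS_\alpha h^{-1}$ arbitrarily close to $S_\alpha$, such that*
$$\|E(b_i\circ h)-\Pi_WEb_i\|_{L^1(\Omega)}<\varepsilon\qquad\text{for all }i.$$

*Proof.* Apply Lemma 2 to the functions $Eb_i$, with error $\varepsilon/2$, and regard $\kappa$ as an element of $\mathcal G_W$. Let $\kappa_q$ act on each $(j/q,(j+1)/q)\times W$ as the rescaled copy of $\kappa$. Then $\kappa_q\in\mathcal G_W$ commutes with $S_{1/q}$.

For small $t$, write $\kappa S_t\kappa^{-1}(s,y)=(s,y)+t\,(v_0,v_1)(t,s,y)$ with $v_0,v_1$ smooth. Then
$$\kappa_qS_\alpha\kappa_q^{-1}(\theta,y)=(\theta+p/q,\ y)+\beta\,(v_0/q,\ v_1)(\beta,q\theta,y).$$
By (2), this tends to $S_\alpha$.

By the commutation, $E(b_i\circ\kappa_q)$ does not change if $b_i$ is replaced by $\frac1q\sum_{j<q}b_i\circ S_{j/q}$. These averages converge uniformly to $Eb_i$, regarded as a function of $(\theta,y)$. Moreover,
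$$E((Eb_i)\circ\kappa_q)=E((Eb_i)\circ\kappa),$$
which is within $\varepsilon/2$ of $\Pi_WEb_i$ in $L^1$. Take $h=\kappa_q$ with $q$ large. ∎

### 4.4. The construction

Fix $H_0\in\mathcal D$. All our maps have the form
$$F=HT_\psi H^{-1},\qquad H\in H_0\mathcal G_\Omega,\quad\psi\in\mathcal R(\Omega). \tag{6}$$
They belong to $\mathcal A_\alpha(M)$, and to $\mathcal A^0_\alpha(M)$ if $H_0$ is isotopic to the identity. They satisfy $\sup\|DF^t\|=O(t)$. By Lemma 3,
$$c_i(F)\le|\{d\psi=0\}|+\|E(a_i\circ H)\|_1 . \tag{7}$$

Start with $H=H_0$ and $\psi=0$. At the beginning of stage $n\ge1$, the function $\psi$ is a sum of functions $\psi_C\in\mathcal R(C)$ over the open dyadic cubes $C$ of side $2^{-n}$.

Divide $\Omega$ into the $2^n$ slabs
$$\{y\in\Omega:\ (j-1)2^{-n}<y_\nu<j2^{-n}\},\qquad 1\le j\le 2^n,$$
where $\nu=1$ for odd $n$ and $\nu=2$ for even $n$. For each slab $W$ in turn, make the following two moves. Each move adds one marked map to the sequence.

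**First move: untwist and average.** Write the current $\psi$ as $\psi_0+\psi_1$, where $\psi_1$ is the sum of the terms $\psi_C$ with $C\subset W$. Then $\psi_1\in\mathcal R(W)$ and $\psi_0|_W=0$. By (4), there is $g\in\mathcal G_W$ with $HgT_{\psi_0}(Hg)^{-1}$ arbitrarily close to the current map $F$.

Apply Lemma 8 to $b_i=a_i\circ H\circ g$, $i\le n$, with $\varepsilon=4^{-n}$. Put
$$H'=Hgh,\qquad F'=H'T_{\psi_0}H'^{-1}.$$
Since $h$ commutes with $\sigma_{\psi_0}$, the map $F'$ can be taken arbitrarily close to $F$.

The map $g$ preserves the volume on $\mathbb T\times W$ and is the identity elsewhere. So $\Pi_WEb_i=\Pi_WE(a_i\circ H)$, and
$$\|E(a_i\circ H')-\Pi_WE(a_i\circ H)\|_1<4^{-n}\qquad(i\le n). \tag{8}$$
Mark $F'$ with the set $A=H(\mathbb T\times W)=H'(\mathbb T\times W)$. On this set $F'$ is conjugate to $S_\alpha|_{\mathbb T\times W}$, so its eigenfunctions span $L^2(A)$.

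**Second move: twist again.** For each dyadic cube $C\subset W$ of side $2^{-n-1}$, Lemma 7 gives an element of $\mathcal R(C)$ whose differential vanishes on at most the fraction $2^{-n}$ of $C$. Let $\psi_2$ be the sum of these functions. Put
$$F''=H'T_{\psi_0+\lambda\psi_2}H'^{-1},$$
marked with the empty set. For small $\lambda>0$, it is arbitrarily close to $F'$.

Both moves preserve the form (6), by (5). After the last slab, $\psi$ has the form required at the beginning of stage $n+1$.

### 4.5. Verification

The maps $F$, $F'$ and $F''$ preserve $A$ and agree outside it, and $\mu(A)=2^{-n}$. This gives (i).

During one stage, the modifications of $H$ do not change the sets $H(\mathbb T\times W)$ for the slabs $W$ of that stage. Hence the marked sets of each stage partition $M$ up to a null set. This gives (iii). Condition (iv) was noted after (6).

To prove (ii), we bound the two terms in (7). Throughout stage $n\ge2$,
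$$|\{d\psi=0\}|\le2^{-(n-1)}+2^{-n}.$$

Fix $i$, and let $\varphi_n=E(a_i\circ H)$ at the end of stage $n$. Let $\Pi_n$ be the conditional expectation onto the slabs of stage $n$, that is, the product of their operators $\Pi_W$. By (8),
$$\|\varphi_n-\Pi_n\varphi_{n-1}\|_1\le2^{-n}\qquad(n\ge i).$$
Consecutive stages use different coordinates. Therefore $\Pi_n\Pi_{n-1}\varphi_{n-2}=\int_\Omega\varphi_{n-2}=0$, and
$$\|\varphi_n\|_1\le2^{-n}+2^{-(n-1)}\qquad(n>i).$$
By (8) again, throughout stage $n+1$ we have $\|E(a_i\circ H)\|_1\le\|\varphi_n\|_1+2^{-n-1}$. This proves (ii).

Proposition 4 now gives a limit $f$ with the required properties, arbitrarily close to $H_0S_\alpha H_0^{-1}$. It lies in the closed set $\mathcal A_\alpha(M)$, and in $\mathcal A^0_\alpha(M)$ if $H_0$ is isotopic to the identity. This proves both density statements.

If $H_0=\mathrm{id}$, every map in the sequence equals $S_\alpha$ near $M\setminus(\mathbb T\times\Omega)$. This set contains the boundary and all points with nontrivial stabilizer, so the assertion about jets follows. ∎

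## 5. Proof of Theorem B

Let $J=(0,1)^{m-2}$ and $Y=\mathbb T^2\times J$, with coordinates $(\theta,x,r)$. Let $M_0\subset M$ be the open set given by Lemma 1(a).

A *model* is a pair $(H,\omega)$, where $H:Y\to M_0$ is a volume-preserving diffeomorphism and $\omega\in C_c^\infty(\mathbb T\times J)$ satisfies
$$\int_{\mathbb T}\omega(x,r)\,dx=0\qquad\text{for all }r\in J.$$
Its vector field is $H_*(\omega(x,r)\partial_\theta)$, extended by zero to $M$. The derivatives of its flow grow at most linearly in time.

Given a model, put $b_i=a_i\circ H$ and $\bar b_i(r)=\iint b_i\,d\theta\,dx$. Define
$$e=|\{d\omega=0\}|,\qquad p_i=\|Eb_i\|_{L^1(\mathbb T\times J)},\qquad\bar p_i=\|\bar b_i\|_{L^1(J)}.$$

We start with a model with $\omega=0$. Stage $n$ passes from the current model to a new one by finitely many arbitrarily small changes of the vector field. In describing this stage, we put $\eta=2^{-n}$ and consider only indices $i\le n$.

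### Step 1. Preparing the next coordinates

Put $u(x,r)=\int_0^x\omega(\xi,r)\,d\xi$, so that $u\in C_c^\infty(\mathbb T\times J)$. Choose a closed cube $J_0=[\tau,1-\tau]^{m-2}$ such that
$$|J\setminus J_0|<\eta,\qquad\operatorname{supp}u\subset\mathbb T\times\operatorname{int}J_0 .$$

We construct $\Phi\in\mathcal G(\mathbb T\times J)$ with two properties. To state them, write
$$\mathcal Mg(r)=\int_{\mathbb T}g(\Phi(\xi,r))\,d\xi,$$
and regard functions on $J$ as functions on $\mathbb T\times J$.

- (a) $\|\mathcal M\bar b_i\|_1\le2\eta$.
- (b) No circle $\Phi(\mathbb T\times\{r\})$ is contained in $\mathbb T\times J_0$.

On $(\eta,1)\times J$, let $\Phi$ be a rescaled copy of the map given by Lemma 2 for the functions $\bar b_i$, with error $\eta$. Since $\int\bar b_i=0$ and $|\bar b_i|\le1$, this ensures (a).

On $(0,\eta)\times J$, let $\Phi$ be the time-one map of
$$-(\partial_{r_1}K)\,\partial_\xi+(\partial_\xi K)\,\partial_{r_1},\qquad K=(\xi-\eta/2)\chi(\xi,r).$$
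Here $\chi\ge0$ is compactly supported in $(0,\eta)\times J$ and equals $1$ near $\{\eta/2\}\times J_0$. On $\{\xi=\eta/2\}$ the field is $\chi\partial_{r_1}$. So $\Phi$ moves each point $(\eta/2,r)$, $r\in J_0$, out of $\mathbb T\times J_0$. If $r\notin J_0$, the fixed point $(0,r)$ is already outside. This proves (b).

We claim that for every $\rho\in C^\infty(\mathbb R)$ there is $\tilde\rho\in C_c^\infty(\mathbb T\times J)$ with
$$\tilde\rho(\theta,r)=\rho(r_1)\quad\text{for }r\in J_0,\qquad\mathcal M\tilde\rho=0. \tag{9}$$
Choose $g\in C_c^\infty(J)$ equal to $\rho(r_1)$ on $J_0$, and a smooth $\zeta\ge0$ on $J$ whose zero set is $J_0$. By (b), $\mathcal M\zeta>0$ everywhere. Also, $\mathcal Mg$ has compact support. With $\pi$ the projection to $J$, the function
$$\tilde\rho=g-\zeta\cdot\Big(\frac{\mathcal Mg}{\mathcal M\zeta}\circ\pi\circ\Phi^{-1}\Big)$$
satisfies (9).

### Step 2. Averages along a slow drift

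For $\varepsilon>0$, define
$$\Delta_{i,\varepsilon}(r)=\sup_{\theta\in\mathbb T,\ 0<\delta\le\varepsilon}\Big|\int_{\mathbb T}b_i\Big(\theta+\frac{u(x,r)}\delta,\,x,\,r\Big)dx-\bar b_i(r)\Big| .$$

Fix $r$, and approximate $b_i(\cdot,\cdot,r)$ uniformly by trigonometric polynomials. On the set where $\partial_xu=\omega\ne0$, the contribution of each nonzero $\theta$-frequency tends to zero as $\delta\to0$, uniformly in $\theta$. This is the Riemann–Lebesgue argument of Lemma 3. Hence
$$\lim_{\varepsilon\to0}\Delta_{i,\varepsilon}(r)\le2\,|\{x:\omega(x,r)=0\}|.$$
The set $\{\omega=0,\ d\omega\ne0\}$ is null, so $|\{\omega=0\}|\le e$. By dominated convergence, we can fix $\varepsilon>0$ such that
$$\int_J\Delta_{i,\varepsilon}\le2e+\eta. \tag{10}$$

### Step 3. The perturbations

Choose disjoint nondegenerate compact intervals $I_1,\dots,I_N\subset[\tau,1-\tau]$, each of length less than $\eta$, which cover all but a length less than $\eta$ of this interval. Choose smooth functions $\rho_j\ge0$, equal to $1$ on $I_j$, supported in pairwise disjoint subintervals of $(0,1)$ of length less than $\eta$. Choose also a smooth $\rho_0\ge0$ whose zero set is $\bigcup_jI_j$. Put
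$$Y_j=\{(\theta,x,r):r\in J_0,\ r_1\in I_j\}.$$
Then $|Y_j|<\eta$ and $\sum_j|Y_j|>1-2\eta$.

Start with the function $\delta(\theta,r)=0$, and go through the list
$$\rho_1,\ r_1\rho_1,\ \rho_2,\ r_1\rho_2,\ \dots,\ \rho_N,\ r_1\rho_N,\ \rho_0$$
of functions of $r_1$. For each entry $\rho$, add $\lambda\tilde\rho$ to $\delta$. Each coefficient $\lambda>0$ is chosen after the previous ones, as small as we please, and so that $\sup|\delta|<\varepsilon$ remains true.

After each addition, append to our sequence the time-one map of $H_*V_\delta$, where
$$V_\delta=\omega(x,r)\,\partial_\theta+\delta(\theta,r)\,\partial_x .$$
These fields are compactly supported and divergence-free, and they preserve $r$. Each addition changes the field only for $r$ in a set of measure less than $2\eta$. This gives condition (i) of Proposition 4.

On each $Y_j$, the function $\delta$ is first zero, then a positive constant, and from then on of the form $\lambda+\lambda'r_1$ with $\lambda,\lambda'>0$. At any step, the constant case occurs for at most one $j$. In the last two cases, the volume-preserving map
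$$\sigma(\theta,x,r)=\big(\theta+u(x,r)/\delta,\ x,\ r\big) \tag{11}$$
satisfies $\sigma_*(\delta\,\partial_x)=V_\delta$ on $Y_j$, because $\delta$ depends only on $r_1$ there.

In the constant case, the time-one map on $Y_j$ is thus conjugate to a fixed rotation in $x$. At that step we mark the set $H(Y_j)$. At all other steps we mark the empty set. This gives (iii).

We now bound $c_i(F)$ for every map $F$ of this stage, by splitting $Y$ into three invariant parts.

- The complement of $\bigcup_jY_j$, together with the possible $Y_j$ on which $\delta$ is a positive constant, contributes at most $3\eta$.
- By Lemma 3, the sets $Y_j$ on which $\delta=0$ contribute at most $e+p_i$ in total.
- On the interiors of the remaining $Y_j$, apply Lemma 3 to $b_i\circ\sigma$, with $x$ as the circle variable. Here $d\delta\ne0$. By (10), the total contribution is at most $\bar p_i+2e+\eta$.

Therefore
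$$c_i(F)\le p_i+\bar p_i+3e+4\eta. \tag{12}$$

### Step 4. The next model

After the last addition, $\delta$ is positive and independent of $\theta$ for $r\in J_0$. Define $\sigma$ by (11) for $r\in J_0$, and as the identity elsewhere. By the choice of $J_0$, it is a volume-preserving diffeomorphism of $Y$, and $\sigma_*(\delta\,\partial_x)=V_\delta$ on all of $Y$.

Define a volume-preserving diffeomorphism $\Theta$ of $Y$ by
$$\Theta(\theta',x',r')=(\theta,\theta',r),\qquad\text{where }(\theta,r)=\Phi(x',r').$$
Put
$$H'=H\sigma\Theta,\qquad\omega'=\delta\circ\Phi.$$
By (9), $\int\omega'\,dx'=\mathcal M\delta=0$, so $(H',\omega')$ is a model. Since $\Theta_*(\omega'\partial_{\theta'})=\delta\,\partial_x$, its vector field is exactly the last field $H_*V_\delta$ of this stage. In particular, (iv) holds.

Let $P_i(\theta,r)=\int b_i\circ\sigma\,dx$. Then $E(a_i\circ H')=P_i\circ\Phi$. By (10) and $|J\setminus J_0|<\eta$,
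$$\|P_i-\bar b_i\|_1\le2e+3\eta.$$
Also, $d\delta\ne0$ on the interior of each $Y_j$. Using (a) and the fact that $\mathcal M$ is an $L^1$ contraction, we find that the quantities attached to the new model satisfy
$$e'\le2\eta,\qquad\bar p_i'\le2e+5\eta,\qquad p_i'\le\bar p_i+2e+3\eta. \tag{13}$$

### Conclusion

As $n\to\infty$, the inequalities (13) show in turn that $e\to0$, $\bar p_i\to0$ and $p_i\to0$ for each $i$. By (12), condition (ii) holds.

Every change of the vector field can be made arbitrarily $C^\infty$-small, and the time-one map depends continuously on the field. We can therefore make the fields converge to an arbitrarily small $\mu$-preserving field $V$ whose time-one map $f$ satisfies the conclusions of Proposition 4. All the approximating fields vanish near $\partial M$, so $V$ vanishes to infinite order there.

It remains to pass from $f$ to the flow $\phi^t$ of $V$. The flow has the same topological entropy as $f$. Its spectrum is singular, because the preimage of a null set under $\mathbb R\to\mathbb T$ is null. Finally, for bounded $a$, the set $\{a\circ\phi^s:0\le s\le1\}$ is uniformly bounded and compact in $L^2$. Splitting each time into its integer and fractional parts, mixing of all orders for $f$ therefore implies mixing of all orders for the flow. ∎
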